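\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\Ds}{\mathbb D}
\newcommand{\Us}{\mathsf U}
\newcommand{\Vs}{\mathsf V}
\newcommand{\ul}{\underline}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Nonlocalized 3D gravity waves above a flat bottom]{Global 3D gravity waves above a flat bottom for nonlocalized data}
\author{Claude}
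\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quartic energy inequality for the 3D gravity waves system above a flat bottom, together with a version that is localized in space. We use it to show that data which are small in the unweighted space $H^N\cap\dot H^{-1/2}$, with $N$ large, generate global solutions that have bounded energy and scatter. The exponent $-1/2$ is the threshold for the solution to stay close to the linear flow. With no assumption at low frequency, data of size $\ep$ have lifespan at least $\ep^{-8+}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The gravity waves system above a flat bottom}
An ideal irrotational fluid fills the region $\{(x,y):x\in\R^2,\ -1<y<h(t,x)\}$ and moves under unit gravity, without surface tension. Its velocity is the gradient of a harmonic function $\phi$ with $\p_y\phi=0$ on the bottom. Let $\psi$ and $(V,B)$ be the traces of $\phi$ and $(\n\phi,\p_y\phi)$ on the surface, where $\n=\n_x$. Then $\n\psi=V+B\n h$, the Dirichlet--Neumann operator is $G(h)\psi=B-V\cdot\n h$, and
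\begin{equation}\label{ww}
\p_th=G(h)\psi,\qquad \p_t\psi=-h-\tfrac12|\n\psi|^2+\tfrac12(1+|\n h|^2)B^2 .
\end{equation}
The Hamiltonian $\mathcal H=\frac12\int(\psi G(h)\psi+h^2)\,dx$ is conserved. In diagonal form the system reads
\begin{equation}\label{diag}
(\p_t+i\Lambda)u=\N,\qquad u=h+i\Lambda\psi,\qquad \Lambda=\sqrt{|\n|\tanh|\n|},
\end{equation}
where $\N$ is at least quadratic. We measure solutions by
\[
\E_N(t)=\|h\|_{H^N}+\|(V,B)\|_{H^{N-1/2}},\qquad
\|u\|_{\widehat W^\gamma}=\sum_{\la\in2^{\mathbb Z}}\jp\la^\gamma\|P_\la u\|_{L^\infty}.
\]

\subsection{Motivation and the main results}
Wang \cite{W1} proved local existence of small solutions of \eqref{ww}, with the inequality
\begin{equation}\label{wang}
\frac{d}{dt}E\lesssim\big(\|u\|_{\widehat W^{4,\alpha}}+\|u\|_{\widehat W^4}^2\big)E
\end{equation}
for an energy $E$ of order $N\ge6$. Here $\widehat W^{4,\alpha}$ carries an extra factor $\la^\alpha$, $0<\alpha\le1$, at low frequency. In \cite{W2} he deduced global existence for data that decay in space, with an energy bound that grows like a small power of $t$. For data that are only small in Sobolev spaces there is no uniform decay rate. Even for linear waves, Sobolev norms control the time integral of neither term in \eqref{wang}.

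Our main theorem gives a global, uniform energy bound without any spatial weight.

\begin{theorem}\label{main}
Let $N\ge200$ be an integer and let $\ep\le\ep_0(N)$. Assume that
\begin{align}
\|h_0\|_{H^{N+1/2}}+\|\Lambda\psi_0\|_{H^N}&\le\ep,\label{high}\\
\|h_0+i\Lambda\psi_0\|_{\dot H^{-1/2}}&\le\ep.\label{low}
\end{align}
Then \eqref{ww} has a unique global solution with $u\in C(\R;H^{N-1})$, and
\begin{equation}\label{concl}
\sup_{t\in\R}\E_N(t)\lesssim\ep,\qquad \sup_{t\in\R}\|u(t)-e^{-it\Lambda}u_0\|_{\dot H^{-1/2}}\lesssim\ep^2 .
\end{equation}
Moreover, $e^{it\Lambda}u(t)$ converges in $\dot H^{-1/2}\cap H^{N-1}$ as $t\to\pm\infty$.
\end{theorem}

The first step is to remove the linear term from \eqref{wang}. We call a solution \emph{smooth} if $u$ is continuous in time with values in $H^\infty$.

\begin{theorem}\label{quartic}
Let $N\ge30$ be an integer. There are $\delta>0$ and a functional $E_N$ of $(h,\psi)$ such that every smooth solution with $\|u\|_{\widehat W^{20}}\le\delta$ satisfies
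\[
E_N\sim\E_N^2,\qquad \Big|\frac d{dt}E_N\Big|\lesssim\|u\|_{\widehat W^{20}}^2E_N .
\]
\end{theorem}

By itself this gives the lifespan $\ep^{-2}$ under \eqref{high} alone, where \eqref{wang} gives $\ep^{-1}$. Our method gives considerably more.

\begin{theorem}\label{life}
Let $N\ge200$ be an integer, let $\theta>0$, and let $\ep\le\ep_0(N,\theta)$. Under \eqref{high} alone, the solution exists and satisfies $\E_N(t)\lesssim\ep$ for $|t|\le\ep^{-8+\theta}$.
\end{theorem}

\begin{remark}
The exponent in \eqref{low} is the scaling exponent of the KP-II equation, which is the long wave limit of \eqref{ww}. It is sharp for the statement of Theorem \ref{main}. If $\dot H^{-1/2}$ is replaced throughout by $\dot H^{-\sigma}$ with $0\le\sigma<1/2$, the second bound in \eqref{concl} fails, even with $o(\ep)$ in place of $\ep^2$. This is shown in the appendix.
\end{remark}

\begin{remark}
We have not been able to decide whether \eqref{high} alone implies global existence. At frequencies below $\ep^2$ this is a large data problem for a perturbation of KP-II. For KP-II itself, scattering of large localized data was obtained only recently by Chen \cite{Chen}. We have also not optimized the number of derivatives, which is larger than in \eqref{wang}.
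\end{remark}

\subsection{Previous results}
For the local theory we refer to Wu \cite{Wu1}, Lannes \cite{L} and Alazard--Burq--Zuily \cite{ABZ}. In infinite depth, global 3D gravity waves with localized data were constructed by Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu2}. Zheng \cite{Z} proved a quartic energy inequality and almost global existence for nonlocalized data. Ifrim--Pineau--Tataru \cite{IPT} recently proved global existence for nonlocalized data, at a regularity close to scaling and far below ours.

These long time results do not cover finite depth. There $\Lambda(\xi)=|\xi|-|\xi|^3/6+\cdots$, so three long waves can be almost resonant. Above a flat bottom, Harrop-Griffiths--Ifrim--Tataru \cite{HGIT} obtained the lifespan $\ep^{-2}$ in 2D. To our knowledge, the only earlier global result for \eqref{ww} is \cite{W2}. It assumes \eqref{high} with $N=1000$, smallness in a norm with weight $|x|$, and smallness of $\|\widehat{u_0}\|_{L^\infty}$. These hypotheses imply ours. They also give pointwise decay, which cannot hold uniformly in our class of data.

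\subsection{Main ideas and the outline of this paper}
We build an energy density of order $N$ that obeys a local conservation law with a source of the form $W^2Z^2$. Here $W(t,x)$ is the size near $x$ of a few derivatives of the solution, and $Z(t,x)$ is the size of $N$ derivatives. Short waves carry this density slowly, so longer waves cross it transversally. This bounds $WZ$ in $L^2_{t,x}$ and avoids the false endpoint Strichartz estimate in $L^2_tL^\infty_x$.

The dispersive bounds are proved for \eqref{diag} with a loss of derivatives. We recover the loss by interpolating between the quadratic variation of the profile and the energy.

Several ingredients come from earlier work. Cubic corrections of quasilinear energies are used in \cite{AD,HIT,IP,Z}. The good unknowns are due to Alinhac \cite{Al1}, and we use them inside the fluid as in Masmoudi--Rousset \cite{MR}. The strategy of closing a quasilinear problem through bilinear $L^2$ bounds, derived from density-flux identities, is due to Ifrim--Tataru \cite{IT} and is central in \cite{IPT}. Our weight is related to those of Planchon--Vega \cite{PV} and Alinhac \cite{Al2}. At low frequency we adapt the analysis of KP-II by Hadac--Herr--Koch \cite{HHK}.

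\medskip
\noindent\textbf{Outline.} Section \ref{s2} collects linear tools. Section \ref{s3} gives localized estimates for the velocity and the pressure. Section \ref{s4} constructs the conservation law. Section \ref{s5} proves Theorem \ref{quartic} and the bilinear bound. Section \ref{s6} proves Theorems \ref{main} and \ref{life}.

\section{Preliminary}\label{s2}

\subsection{Notations}
Implicit constants may depend on $N$ and $\theta$. The numbers $\la,\mu,\nu,L$ are dyadic, and $\la_-=\min(\la,1)$. The projection $P_{\le\la}$ has a smooth radial symbol, equal to $1$ for $|\xi|\le\la$ and to $0$ for $|\xi|\ge2\la$. We put $P_{>\la}=1-P_{\le\la}$, $P_\la=P_{\le\la}-P_{\le\la/2}$ and $f_\la=P_\la f$. We also write $f^+=f$ and $f^-=\bar f$. The strip is $\mathcal S=\R^2_x\times(-1,0)_z$, and $\p_3=\p_z$. Repeated indices $i,l$ are summed over $\{1,2,3\}$, and $j,k$ over $\{1,2\}$.

We use the local theory \cite[Chapter 4]{L}, \cite{ABZ,W1} in the following form. Data $u_0\in H^\infty$ that are small in $H^{10}$ generate a smooth solution, which continues as long as it stays small in $H^{10}$. Solutions that are small in $H^{10}$ are unique. On bounded time intervals they depend continuously, in $L^2$, on their data in $H^{10}$.

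\subsection{Localized estimates}
An \emph{envelope} is a function $Y\ge0$ on $\R^2$ with $Y(y)\le C\jp{x-y}^CY(x)$. The constant $C$ will never depend on the solution. Let $\Ds_x$ be the unit disc centered at $x$, or its product with $(-1,0)$ for functions on $\mathcal S$. We write
\[
f=O_r(Y)\ \text{ if }\ \|f\|_{H^r(\Ds_x)}\lesssim Y(x),\qquad
f=O_*(Y)\ \text{ if }\ \|f\|_{L^1(\Ds_x)}\lesssim Y(x),
\]
for all $x$. The sign $\cap$ means that two such bounds both hold. The function
\[
[f]_r(x)=\Big(\int\jp{x-y}^{-6}\|f\|^2_{H^r(\Ds_y)}\,dy\Big)^{1/2}
\]
is an envelope, $f=O_r([f]_r)$, and $\|[f]_r\|_{L^2}\sim\|f\|_{H^r}$. If $f=O_r(Y)$, then $\|[f]_r\|_{L^4}\lesssim\|Y\|_{L^4}$ by Young's inequality. We use four rules.

\begin{itemize}
\item[(R1)] If $f=O_2(Y_1)\cap O_r(Y_2)$ and $g=O_2(Y_3)\cap O_r(Y_4)$, then $fg=O_r(Y_1Y_4+Y_2Y_3)$. Also $\p^\gamma f\,\p^{\gamma'}g=O_0(Y_1Y_4+Y_2Y_3)$ if $|\gamma|+|\gamma'|=r$. For small $h$, the function $h/(1+h)$ obeys the same bounds as $h$. Taking a trace costs half a derivative.

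\item[(R2)] If $m$ is a multiplier with a symbol of order $d$ that is smooth on $\R^2$, then for every $n$
\[
\|mf\|^2_{H^{r-d}(\Ds_x)}\lesssim_n\int\jp{x-y}^{-n}\|f\|^2_{H^r(\Ds_y)}\,dy .
\]
In particular $m$ maps $O_r(Y)$ to $O_{r-d}(Y)$. Symbols with values in $L^2_z$, and their adjoints, are allowed.

\item[(R3)] Let $m$ have order $0$, let $r\ge3$, and let $V,f=O_3(Y_1)\cap O_r(Y_2)$. Then
\[
\sum_{\la\ge1}\la^{2r}\big|[mP_\la,V\cdot\n]f\big|^2=O_*(Y_1^2Y_2^2).
\]

\item[(R4)] Let $f\in H^r$. Suppose that, for every envelope $Y'$, the bound $f=O_r(Y')$ implies $f=O_r(Y+\delta Y')$, with $\delta$ small. Then $f=O_r(Y)$.
\end{itemize}

Rule (R1) consists of the usual tame estimates on a fixed domain of dimension at most three. Rules (R2) and (R3) follow from their global versions by cutting off near $x$; see \cite[Lemma 2.100]{BCD} for the commutator. The distant parts are harmless, because away from the origin the kernels are smooth and decay rapidly, also in $\la$. For (R4), let $K$ be the best constant in $f=O_r(Y+\tau)$, where $\tau>0$. It is finite and satisfies $K\le C+C\delta K$. Now let $\tau\to0$.

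\subsection{The linear flow}
Write $\Lambda(r)=\sqrt{r\tanh r}$. With $\tau=\tanh r$ one computes
\[
4\Lambda^3\Lambda''=-\big(\tau-r(1-\tau^2)\big)^2-4r^2\tau^2(1-\tau^2)<0 .
\]
Together with the expansions at $0$ and $\infty$, this gives
\begin{equation}\label{Lam}
\Lambda\sim r\jp r^{-1/2},\qquad\Lambda'\sim\jp r^{-1/2},\qquad-\Lambda''\sim r\jp r^{-5/2}.
\end{equation}
Hence, for $r_1\le r_2$,
\begin{equation}\label{subadd}
\Lambda(r_1)+\Lambda(r_2)-\Lambda(r_1+r_2)=\int_0^{r_1}\big(\Lambda'(r)-\Lambda'(r+r_2)\big)\,dr\gtrsim\Lambda(r_1)\min(1,r_2)^2 .
\end{equation}
For signs $\iota_1,\iota_2,\iota_3$ put $\Phi=\iota_1\Lambda(\xi_1)+\iota_2\Lambda(\xi_2)+\iota_3\Lambda(\xi_3)$. Since $\Lambda$ is increasing, \eqref{subadd} implies
\begin{equation}\label{phase}
|\Phi|\gtrsim\Lambda(\mu)\la_-^2\qquad\text{if }\xi_1+\xi_2+\xi_3=0,\quad|\xi_1|\sim\mu\lesssim\la\sim|\xi_2|\sim|\xi_3| .
\end{equation}

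Let $\Us^p$ be the atomic space with atoms $\sum_n1_{I_n}(t)e^{-it\Lambda}f_n$. Here the $I_n=[t_n,t_{n+1})\cap\R$ form a finite partition of $\R$, and $\sum\|f_n\|_{L^2}^p\le1$. Let $\Vs^p$ be the space of right-continuous $f$ for which $e^{it\Lambda}f$ has finite $p$-variation in $L^2$. Its norm is that variation plus $\|f\|_{L^\infty L^2}$. Let $Q_{<M}$ and $Q_{\ge M}=1-Q_{<M}$ be smooth cutoffs of the time frequency of $e^{it\Lambda}f$.

The following facts are in \cite[Section 2]{HHK}, whose spaces differ from ours only by free solutions.

\begin{itemize}
\item[(F1)] $\Us^p\subset\Vs^p\subset\Us^q$ for $p<q$. For $K\ge1$, each $f\in\Vs^2$ is a sum $f'+f''$ with $K^{-1}\|f'\|_{\Us^2}+e^K\|f''\|_{\Us^4}\lesssim\|f\|_{\Vs^2}$.
\item[(F2)] $Q_{<M}$ is uniformly bounded on $\Vs^p$, and $\|Q_{\ge M}f\|_{L^2_{t,x}}\lesssim M^{-1/2}\|f\|_{\Vs^2}$.
\item[(F3)] If $(\p_t+i\Lambda)f=F\in L^1L^2$ and $f=0$ for $t\le0$, then $\|f\|_{\Us^2}\lesssim\sup_{\|g\|_{\Vs^2}\le1}|\int\jp{F,g}\,dt|$.
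\end{itemize}

\begin{lemma}
Let $f$ and $g$ have spatial frequencies of size $\mu$ and $\la$, with $\mu\lesssim\la$, and let $0<\theta\le1/100$. Then
\begin{align}
\|g\|_{L^4_{t,x}}&\lesssim\jp\la^{3/8}\|g\|_{\Vs^3}\lesssim\jp\la^{3/8}\|g\|_{\Vs^2}^{2/3}\|g\|_{L^\infty L^2}^{1/3},\label{L4}\\
\|fg\|_{L^2_{t,x}}&\lesssim(\mu_-/\la_-)^{1/2-\theta}\jp\la^{3/4}\|f\|_{\Vs^2}\|g\|_{\Vs^2}.\label{bil}
\end{align}
\end{lemma}

\begin{proof}
We have $\|e^{it\Lambda}P_\la\|_{L^1\to L^\infty}\lesssim\jp\la^{3/2}|t|^{-1}$ for all $\la$; see \cite[Theorem 1]{GPW} and \cite[Section 2]{W2}. The $TT^*$ argument gives the $L^4$ bound for free waves, hence for $\Us^4\supset\Vs^3$. The second inequality in \eqref{L4} is immediate from the definition of the variation.

If $\mu\gtrsim\la_-$, then \eqref{bil} follows from \eqref{L4}. Let $\mu\ll\la_-$. For $|\eta|\sim\mu$ and $|\xi-\eta|\sim\la$, \eqref{Lam} shows that the radial derivative in $\eta$ of $\Lambda(\eta)+\Lambda(\xi-\eta)$ is $\gtrsim\la_-^2+\sin^2\angle(\eta,\xi)$. Over this region, polar coordinates give
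\[
\int\delta_0\big(\tau-\Lambda(\eta)-\Lambda(\xi-\eta)\big)\,d\eta\lesssim\mu\int_0^{2\pi}\frac{d\varphi}{\la_-^2+\sin^2\varphi}\lesssim\frac\mu{\la_-}.
\]
By Plancherel and Cauchy--Schwarz, the bilinear bound holds for free waves with constant $(\mu/\la_-)^{1/2}$. It therefore holds on $\Us^2\times\Us^2$. Now decompose $f$ and $g$ by (F1), with $e^K=\la_-/\mu$. The terms that contain $f''$ or $g''$ are estimated in $L^4\times L^4$.
\end{proof}

\section{The Dirichlet--Neumann operator and the pressure}\label{s3}

In Sections \ref{s3}--\ref{s5}, $N\ge30$ and $u$ is a smooth solution with $\|u\|_{\widehat W^{20}}\le\delta$. Define
\begin{gather*}
\kappa_\la(y)=\la_-^2\jp{\la_-y}^{-6},\qquad W_\la=(\kappa_\la*|u_\la|^2)^{1/2},\\
W=\sum_\la\jp\la^{20}W_\la,\qquad\widetilde W=(\jp\cdot^{-3}*W^2)^{1/2}.
\end{gather*}
Both $W$ and $\widetilde W$ are envelopes, and $W\lesssim\widetilde W\lesssim\|u\|_{\widehat W^{20}}$. The reproducing formula for $u_\la$ and Cauchy--Schwarz give
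\begin{equation}\label{ptw}
|u_\la(x+y)|\lesssim\jp\la\jp{\la_-y}^3W_\la(x).
\end{equation}
A multiplier adapted to frequency $\la$ preserves bounds of this form, up to the size of its symbol. Hence $(h,\n\psi)=O_{18}(W)$.

\subsection{A fixed point type formulation}
As in \cite{W1}, we flatten the domain by $y=z+\rho$, where $\rho=(1+z)h$, and solve by iteration around the flat strip. Put $J=1+h$. The Eulerian derivatives become the commuting operators
\[
D_i=\p_i-J^{-1}\p_i\rho\,\p_z,\qquad i\in\{t,1,2,3\}.
\]
Write $D=(D_1,D_2,D_3)$, and let $X'$ denote the horizontal part of a vector $X$. Let $v$ be the velocity, let $\pi$ be the pressure plus $y$, and let $\Pi=D\pi$. Then
\begin{equation}\label{euler}
(D_t+v\cdot D)v+\Pi=0,\qquad D\cdot v=0,\qquad D\cdot\Pi=-D_iv_lD_lv_i,\qquad D\times v=D\times\Pi=0 .
\end{equation}
On the bottom $v_3=\Pi_3=0$. On the top $v=(V,B)$ and $\pi=h$. Thus $\Pi'=a\n h$ there, where $a=1-\Pi_3|_{z=0}$ is the Taylor coefficient, and
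\begin{equation}\label{surf}
(\p_t+V\cdot\n)h=B,\qquad(\p_t+V\cdot\n)V=-a\n h .
\end{equation}

Define
\[
\mathcal K=\frac{\cosh((1+z)|\n|)}{\cosh|\n|},\qquad
\mathcal Lf=\Big(\mathcal Kf,\ -\frac{\sinh((1+z)|\n|)}{|\n|\cosh|\n|}\n\cdot f\Big).
\]
Any field $X\in H^\infty(\mathcal S)$ with $X_3=0$ on the bottom can be written as
\begin{equation}\label{divcurl}
X=\mathcal L(X'|_{z=0})+\mathcal G(\operatorname{div}X,\operatorname{curl}X),
\end{equation}
with a fixed linear operator $\mathcal G$. Indeed, the difference $\widetilde X=X-\mathcal L(X'|_{z=0})$ solves
\[
\Delta_{x,z}\widetilde X=\n_{x,z}\operatorname{div}X-\operatorname{curl}\operatorname{curl}X .
\]
On the top, $\widetilde X'=0$ and $\p_z\widetilde X_3=\operatorname{div}X$. On the bottom, $\widetilde X_3=0$ and $\p_z\widetilde X'$ is given by components of $\operatorname{curl}X$. We let $\mathcal G$ be the solution operator of these problems.

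Each component solves a Dirichlet--Neumann problem in the strip, which is coercive. The usual $H^r$ estimates therefore persist with the weights $\jp{c_n(\cdot-x)}^{-n}$, since for small $c_n$ the commutators are absorbed. So for real $r\ge2$, the operator $\mathcal G$ maps $O_{r-1}(Y)$ to $O_r(Y)$, and $\mathcal L$ maps $O_{r-1/2}(Y)$ to $O_r(Y)$.

Put $\mathbf b=J^{-1}\n_{x,z}\rho$, so that $\n_{x,z}=D+\mathbf b\,\p_z$. Then \eqref{euler} and \eqref{divcurl} give
\begin{equation}\label{fix}
v=\mathcal L\n\psi+\mathcal T_hv,\qquad\Pi=\mathcal L\n h-\mathcal G(D_iv_lD_lv_i,0)+\mathcal T_h\Pi,
\end{equation}
where
\[
\mathcal T_hX=-\mathcal L(X_3|_{z=0}\n h)+\mathcal G(\mathbf b\cdot\p_zX,\ \mathbf b\times\p_zX).
\]
By (R1), for $r\ge3$,
\begin{equation}\label{Th}
h=O_{r+1/2}(Y),\quad X=O_3(Y_1)\cap O_r(Y_2)\quad\Longrightarrow\quad\mathcal T_hX=O_r(WY_2+YY_1).
\end{equation}
By \cite[Lemma 3.4]{W1}, the quadratic part of $\N$ is
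\begin{equation}\label{N2}
\N^{(2)}=-\n\cdot(h\n\psi)-\Lambda^2(h\Lambda^2\psi)+\tfrac i2\Lambda\big((\Lambda^2\psi)^2-|\n\psi|^2\big).
\end{equation}

\begin{lemma}\label{lossy}
Let $3\le r\le N$ and $(h,\n\psi)=O_{r+1}(Y)$. Then $v,\Pi=O_r(Y)$, and
\[
v-\mathcal L\n\psi=O_r(WY),\qquad\Pi-\mathcal L\n h=O_r(WY).
\]
Moreover $\N=\n\cdot F_1+\Lambda F_2$ with $F_1,F_2=O_{r-1}(WY)$. The difference $\N-\N^{(2)}$ has the same form, with $F_1,F_2=O_{r-1}(W^2Y)$.
\end{lemma}

\begin{proof}
Apply \eqref{fix}, \eqref{Th} and (R4), first with $(r,Y)=(3,W)$ and then in general. This proves the bounds for $v$, and then those for $\Pi$.

Let $\mathcal T_h^1$ be the part of $\mathcal T_h$ that is linear in $h$. Then
\[
v-\mathcal L\n\psi-\mathcal T_h^1\mathcal L\n\psi=\mathcal T_h(v-\mathcal L\n\psi)+(\mathcal T_h-\mathcal T_h^1)\mathcal L\n\psi=O_r(W^2Y).
\]
Insert these expansions into $G(h)\psi=-\n\cdot\int_{-1}^0v'J\,dz$ and into the second equation of \eqref{ww}. The claims on $\N$ follow from (R1).
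\end{proof}

\subsection{Estimates without loss of derivatives}
Define
\[
\omega=\psi-P_{>1}\Delta^{-1}\n\cdot(B\n h),\qquad U=h+i\Lambda\omega,\qquad Z=[h]_N+[\n\omega]_{N-1/2}.
\]
The corresponding linear velocity and pressure are $\ul v=\mathcal L\n\omega=\n_{x,z}\mathcal K\omega$ and $\ul\pi=\mathcal Kh$. We write $f\approx_r\ul f$ if
\[
\ul f=O_3(W)\cap O_r(Z)\qquad\text{and}\qquad f-\ul f=O_3(W^2)\cap O_r(WZ).
\]

\begin{lemma}\label{sharp}
We have $v\approx_N\ul v$, $(V,B)\approx_{N-1/2}(\n\omega,\Lambda^2\omega)$, $\Pi\approx_{N-1/2}\n_{x,z}\ul\pi$, and
\[
(Dv,\ \n\pi,\ \p_th,\ a-1)\approx_{N-1}(\n_{x,z}\ul v,\ \n\ul\pi,\ \Lambda^2\omega,\ -\Lambda^2h),\qquad\p_ta+\Lambda^4\omega=O_3(W^2).
\]
Furthermore
\begin{equation}\label{equiv}
\|u\|_{H^{N-1/2}}\lesssim\E_N\sim\|U\|_{H^N}\sim\|Z\|_{L^2}\lesssim\|h\|_{H^{N+1/2}}+\|\Lambda\psi\|_{H^N}.
\end{equation}
\end{lemma}

\begin{proof}
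The $O_3$ bounds contained in the relations $\approx$ follow from Lemma \ref{lossy} with $(r,Y)=(17,W)$. That lemma also gives $\n(\omega-\psi)=O_{16}(W^2)$.

At top order we use the identities
\begin{align*}
v-\ul v&=\mathcal L(V-\n\omega)+\mathcal G(\mathbf b\cdot\p_zv,\ \mathbf b\times\p_zv),\\
V-\n\omega&=-P_{\le1}(B\n h)-P_{>1}\n^\perp\Delta^{-1}(\n^\perp B\cdot\n h).
\end{align*}
They show that $v=O_N(Y')$ implies $v-\ul v=O_N(WY'+WZ)$. By (R4), $v\approx_N\ul v$. The bound for $\Pi$ follows from \eqref{fix}, \eqref{Th} with $r=N-1/2$, and (R4). The other relations $\approx$ follow from (R1), from \eqref{surf} and from $\n\pi=\Pi'+\Pi_3\n\rho$.

Next differentiate the equation for $\Pi$ in \eqref{fix} with respect to time. By \eqref{euler} and \eqref{surf}, $\p_th$ and $\p_tv$ are $O_{16}(W)$. So \eqref{Th} and (R4) give $\p_t\Pi-\mathcal L\n\p_th=O_{10}(W^2)$. Since $\p_th-\Lambda^2\omega=O_{16}(W^2)$, the claim on $\p_ta$ follows.

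The equivalences in \eqref{equiv} follow from the relation for $(V,B)$. The two outer inequalities follow from $\n\psi=V+B\n h$, the definition of $\omega$, and the tame product estimate.
\end{proof}

\begin{lemma}\label{Ueq}
Let $\M=(\p_t+i\Lambda)U$ and $\mathcal R_\la=\M_\la+V\cdot\n U_\la$. There are nonnegative functions $W'_\mu,W''_\mu,c_\la$ of $(t,x)$ with
\[
\sum_\mu\jp\mu^5W'_\mu\lesssim W,\qquad\sum_\mu\jp\mu^5W''_\mu\lesssim\widetilde W^2,\qquad\sum_\la c_\la^2\lesssim1,
\]
such that, for all $\mu$ and all $\la\ge1/4$,
\begin{gather*}
|U_\mu(x+y)|\lesssim\jp{\mu_-y}^3W'_\mu(x),\qquad|\M_\mu(x+y)|\lesssim\jp{\mu_-y}^6W''_\mu(x),\\
\|U_\la\|_{L^2(\Ds_{x+y})}\lesssim\jp y^5\la^{-N}(c_\la Z)(x),\qquad
\|\mathcal R_\la\|_{L^2(\Ds_{x+y})}\lesssim\jp y^8\la^{1/2-N}(c_\la WZ)(x).
\end{gather*}
\end{lemma}

\begin{proof}
The functions $U-u$ and $\M-\N$ are multipliers applied to $B\n h$ and to its time derivative. They have frequencies at least $1$ and are $O_{14}(W^2)\cap O_{14}(WZ)$. So the first bound follows from \eqref{ptw}.

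By Lemma \ref{lossy}, the second bound holds with $W''_\mu=\mu\jp\mu^{-10}\kappa_\mu*W^2$. Its sum is controlled because $\sum_\mu\mu\jp\mu^{-5}\kappa_\mu(y)\lesssim\jp y^{-3}$.

We claim that
\begin{equation}\label{sq}
\sum_{\la\ge1/4}\la^{2N}|U_\la|^2=O_*(Z^2),\qquad\sum_{\la\ge1/4}\la^{2N-1}|\mathcal R_\la|^2=O_*(W^2Z^2).
\end{equation}
Since $W$ and $Z$ grow at most like $\jp y^3$, the last two bounds follow by integrating \eqref{sq} against $\jp{\cdot-x}^{-10}$ and $\jp{\cdot-x}^{-16}$ respectively.

The first part of \eqref{sq} is the localized Littlewood--Paley inequality. In the second part, the terms with $\la<4$ are handled by Lemma \ref{lossy} with $Y=Z$. For $\la\ge4$ we have $\Lambda\omega_\la=m_\la V$, where $m_\la=P_\la\Lambda\Delta^{-1}\operatorname{div}$ has order $-1/2$. By \eqref{surf},
\[
\mathcal R_\la=P_\la(B-\Lambda^2\omega)-[P_\la,V\cdot\n]h-im_\la\big((a-1)\n h\big)-i[m_\la,V\cdot\n]V .
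\]
Now apply Lemma \ref{sharp}, and (R3) with $r=N-1/2$ and $r=N-1$.
\end{proof}

\section{Symmetrization and a local conservation law}\label{s4}

Fix $L\ge1$. For $\alpha\in\{1,2\}^N$ let $\A=\A^\alpha=P_{>L}\p_{\alpha_1}\cdots\p_{\alpha_N}$. The linear energy density and flux are
\[
\ul e=\sum_\alpha\Big(\int_{-1}^0|\A\ul v|^2dz+|\A h|^2\Big),\qquad
\ul q=2\sum_\alpha\int_{-1}^0\A\ul\pi\,\A\ul v'\,dz .
\]
This section proves the following statement.

\begin{proposition}\label{law}
There are real functions $A_0,A,R$, determined at each time by $(h,\psi)$, such that
\begin{equation}\label{cons}
\p_t(\ul e+A_0)+\n\cdot(\ul q+A)=R,\qquad A_0,A=O_*(LWZ^2),\qquad R=O_*(L\widetilde W^2Z^2).
\end{equation}
The constants do not depend on $L$.
\end{proposition}

\subsection{Good unknowns}
Put $[\A;f,g]=\A(fg)-f\A g-g\A f$. If $f=O_3(Y_1)\cap O_{N-1}(Y_2)$ and $g=O_3(Y_3)\cap O_{N-1}(Y_4)$, then
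\begin{equation}\label{comm}
[\A;f,g]=O_0\big(L(Y_1Y_4+Y_2Y_3)\big).
\end{equation}
To see this, write $P_{>L}=1-P_{\le L}$. For the first part use Leibniz' rule and (R1). For the second use that $P_{\le L}\n$ maps $O_0(Y)$ to $O_0(LY)$.

For $f$ on $\mathcal S$ let $f^\alpha=\A f-\A\rho\,D_3f$, and let $h^\alpha=\A h$. Apply $\A$ to $\p_if=D_if+\p_i\rho\,D_3f$, first for $i=3$ and then for $i=t,1,2$. The result is
\begin{gather*}
\A D_if=D_if^\alpha+\A\rho\,D_3D_if-\mathcal C_i(f),\\
\mathcal C_i(f)=[\A;\p_i\rho,D_3f]-J^{-1}\p_i\rho\,[\A;h,D_3f].
\end{gather*}
Therefore \eqref{euler} gives
\[
(D_t+v\cdot D)v^\alpha+D\pi^\alpha=F^\alpha,\qquad D\cdot v^\alpha=d^\alpha,
\]
where $d^\alpha=\mathcal C_i(v_i)$ and
\[
F^\alpha=-v^\alpha\cdot Dv-[\A;v_i,D_iv]+\mathcal C_t(v)+v_i\mathcal C_i(v)+(\mathcal C_1,\mathcal C_2,\mathcal C_3)(\pi).
\]
On the bottom $v_3^\alpha=0$. On the top $\pi^\alpha=ah^\alpha$ and, with $\mathbf n=(-\n h,1)$,
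\[
(\p_t+V\cdot\n)h^\alpha=v^\alpha\cdot\mathbf n+\vartheta^\alpha,\qquad
\vartheta^\alpha=h^\alpha D_3v\cdot\mathbf n-[\A;V_j,\p_jh].
\]

For two tuples $\alpha,\beta$, integrate the equation for $v^\alpha\cdot v^\beta$ over a vertical column of fluid. The boundary terms $ah^\alpha v^\beta\cdot\mathbf n$ and $ah^\beta v^\alpha\cdot\mathbf n$ cancel against those in the equation for $ah^\alpha h^\beta$. We obtain $\p_te^{\alpha\beta}+\n\cdot q^{\alpha\beta}=r^{\alpha\beta}$, where
\begin{align*}
e^{\alpha\beta}&=\int_{-1}^0v^\alpha\cdot v^\beta J\,dz+ah^\alpha h^\beta,\\
q^{\alpha\beta}&=\int_{-1}^0\big((v^\alpha\cdot v^\beta)v+\pi^\alpha v^\beta+\pi^\beta v^\alpha\big)'J\,dz+Vah^\alpha h^\beta,\\
r^{\alpha\beta}&=\int_{-1}^0\big(F^\alpha\cdot v^\beta+F^\beta\cdot v^\alpha+\pi^\alpha d^\beta+\pi^\beta d^\alpha\big)J\,dz\\
&\qquad+a(h^\alpha\vartheta^\beta+h^\beta\vartheta^\alpha)+\big(\p_ta+\n\cdot(aV)\big)h^\alpha h^\beta .
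\end{align*}
Let $e_{jk},q_{jk},r_{jk}$ be the sums of these quantities over $\alpha=(j,\alpha')$ and $\beta=(k,\alpha')$, with $\alpha'\in\{1,2\}^{N-1}$. Let $\ul e_{jk},\ul q_{jk}$ be the quadratic parts of the first two, written in terms of $\ul v,\ul\pi,h$. Thus $\ul e_{jj}=\ul e$ and $\ul q_{jj}=\ul q$.

By Lemma \ref{sharp} and \eqref{comm},
\begin{equation}\label{expand}
e_{jk}-\ul e_{jk},\ q_{jk}-\ul q_{jk}=O_*(WZ^2),\qquad r_{jk}=O_*(LWZ^2),\qquad r_{jj}-\ul r=O_*(LW^2Z^2).
\end{equation}
Here, since $\p_z\ul v_3=-\Delta\omega$ on the top,
\begin{align*}
\ul r=\sum_\alpha\Big\{&2\int_{-1}^0\Big(\A\ul v\cdot\ul F+\A\ul\pi\,[\A;\p_i\rho,\p_z\ul v_i]\Big)dz\\
&-2\A h\,[\A;\p_j\omega,\p_jh]-(\Delta\omega+\Lambda^4\omega)(\A h)^2\Big\},
\end{align*}
and
\[
\ul F=-\A\ul v_i\,\p_i\ul v-[\A;\ul v_i,\p_i\ul v]+[\A;(1+z)\Lambda^2\omega,\p_z\ul v]+[\A;\n_{x,z}\rho,\p_z\ul\pi].
\]

\subsection{The cubic terms}
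The leading part of $\ul r$ is removed by changing the metric in which the derivatives are contracted. Put
\[
b_{jk}=(2N+\tfrac12)\p_j\p_k\Lambda^{-2}h+\tfrac12\delta_{jk}\Lambda^2h,\qquad
\ell_{jk}=(2N+\tfrac12)\p_j\p_k\omega+\tfrac12\delta_{jk}\Lambda^4\omega .
\]
By \eqref{ptw}, $|b|+|\n b|\lesssim W$. Since $\p_th-\Lambda^2\omega=\operatorname{Re}\M$, Lemma \ref{Ueq} gives $|\p_tb-\ell|\lesssim\widetilde W^2$. Hence \eqref{expand} yields
\begin{equation}\label{metric}
\p_t\big((\delta_{jk}+b_{jk})e_{jk}\big)+\n\cdot\big((\delta_{jk}+b_{jk})q_{jk}\big)=\mathcal Q+O_*(L\widetilde W^2Z^2),
\end{equation}
where $\mathcal Q=\ul r+\ell_{jk}\ul e_{jk}+\n b_{jk}\cdot\ul q_{jk}$.

Let $T_c$ denote the trilinear multiplier with symbol $c(\xi_1,\xi_2,\xi_3)$. Then
\[
\mathcal Q=\sum_{\iota\in\{\pm\}^3}T_{c^\iota}(U^{\iota_1},U^{\iota_2},U^{\iota_3}).
\]
We take the symbols symmetric under permutations of the pairs $(\iota_n,\xi_n)$. On a block $|\xi_n|\sim\la_n$, we write $c\in S(M)$ if
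\[
|(\la_1\p_{\xi_1})^{\gamma_1}(\la_2\p_{\xi_2})^{\gamma_2}(\la_3\p_{\xi_3})^{\gamma_3}c|\lesssim M\qquad\text{for }|\gamma_1|+|\gamma_2|+|\gamma_3|\le25 .
\]
Let $c^\flat(\xi_1,\xi_2)=c(\xi_1,\xi_2,-\xi_1-\xi_2)$.

\begin{lemma}\label{symbols}
Let $c=c^\iota$ and $\mu=\la_1\le\la_2\le\la_3$.
\begin{itemize}
\item[(i)] The symbol $c$ vanishes unless two frequencies are at least $1/2$, and $c\in S(\mu\jp\mu^2\la_2^N\la_3^N)$.
\item[(ii)] If $\iota_2=-\iota_3$ and $\la_2\sim\la_3\sim\la\gg\max(\mu,L)$, then $c^\flat\in S(\mu\jp\mu^3\la^{2N-1/2})$.
\end{itemize}
\end{lemma}

\begin{proof}
Say that a linear expression in $U,\bar U$ has order $d$ if, on $|\xi|\sim\la$, its symbol and all scaled derivatives of the symbol are $O(\jp\la^d)$ in $L^2_z$. Then $\ul\pi$ has order $-1/2$, the functions $h$ and $\ul v$ have order $0$, and $\n\omega$ and $\Lambda^2\omega$ have order $1/2$. A derivative adds at most $1$. Passing to $L^\infty_z$ adds at most $1/2$. In $L^1_z$, the field $\ul v$ has order $-1/2$.

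(i) The terms of $\mathcal Q$ are of two types, possibly integrated in $z$. The first type is $f_1\,\A^\alpha f_0\,\A^\beta f_2$. Here $f_0,f_2$ have order at most $0$, and the symbol of $f_1$ is $O(|\xi|\jp\xi)$ in $L^\infty_z$.

The second type is $\A f_0\,[\A;f_1,f_2]$. Here $f_0$ has order at most $0$, and $f_1,f_2$ have order at most $1$. The symbol $p$ of $\A$ satisfies $|\p^\gamma p|\lesssim|\xi|^{N-|\gamma|}$ uniformly in $L$. For $|\xi|\lesssim|\eta|$, the symbol of the bracket is therefore
\[
\xi\cdot\int_0^1\n p(\eta+\tau\xi)\,d\tau-p(\xi)\in S(|\xi||\eta|^{N-1}).
\]
It vanishes if $|\xi|,|\eta|\le1/2$.

In both types, two frequencies are at least $1/2$ and each contributes its $N$-th power. We call them the main frequencies. The third contributes at most $|\xi|\jp\xi^{3/2}$. This proves (i).

(ii) If $\xi_1$ is a main frequency, then $\mu\gtrsim1$ and the term has the acceptable size $\mu^N\la^{N+5/2}$. So let $\xi_2,\xi_3$ be the main frequencies. The following terms gain $\la^{-1/2}$ and are acceptable:
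\begin{itemize}
\item those that contain $\A\ul\pi$, including $\n b_{jk}\cdot\ul q_{jk}$;
\item those in which the high frequency entry of the bracket is $\ul v$, $\p_j\omega$, $(1+z)\Lambda^2\omega$ or $\p_z\ul\pi$, since these have order at most $1/2$;
\item those in which that entry is $\n_{x,z}\rho$, since we may put $\A\ul v$ in $L^1_z$.
\end{itemize}

In the remaining brackets we keep only the terms with one derivative on the low frequency factor. The relative error is $O(\mu/\la)$. With the low frequency factor written first, what is left of $\ul r$ is
\begin{align*}
&-2\int_{-1}^0\p_i\ul v_l\;\n^N\ul v_i\cdot\n^N\ul v_l\,dz\\
&-2N\int_{-1}^0\p_j\big(\ul v_i-\delta_{i3}(1+z)\Lambda^2\omega\big)\;\p_j\n^{N-1}\ul v\cdot\p_i\n^{N-1}\ul v\,dz\\
&-2N\p_j\p_k\omega\;\p_j\n^{N-1}h\cdot\p_k\n^{N-1}h-(\Delta\omega+\Lambda^4\omega)|\n^Nh|^2 .
\end{align*}
We make three replacements, here and in $\ell_{jk}\ul e_{jk}$. Each has relative error $O(\jp\mu/\la)$ in the symbol class. We evaluate the low frequency factor at $z=0$. We set $\xi_2=-\xi_3=\xi$. Finally, we replace the symbol of the high frequency $\ul v$, acting on $\operatorname{Im}U$, by $(i\xi,|\xi|)|\xi|^{-1/2}e^{z|\xi|}$, and we integrate over all $z<0$.

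The term $i=3$ in the second line then vanishes. The integrals of $\ul v_j\ul v_k$, of $\ul v_3\ul v_3$ and of $\ul v_j\ul v_3+\ul v_3\ul v_j$ have symbols $\xi_j\xi_k/(2|\xi|^2)$, $1/2$ and $0$. Put $\Theta=\p_j\p_k\omega\,\xi_j\xi_k/|\xi|^2$. The displayed expression becomes $|\xi|^{2N}$ times
\[
\big(\Delta\omega-(2N+1)\Theta\big)(\operatorname{Im}U)^2-\big(2N\Theta+\Delta\omega+\Lambda^4\omega\big)(\operatorname{Re}U)^2,
\]
and $\ell_{jk}\ul e_{jk}$ becomes $|\xi|^{2N}$ times
\[
\big((2N+\tfrac12)\Theta+\tfrac12\Lambda^4\omega\big)\big((\operatorname{Im}U)^2+(\operatorname{Re}U)^2\big).
\]
Their sum is a multiple of $(\operatorname{Re}U)^2-(\operatorname{Im}U)^2=\frac12(U^2+\bar U^2)$. It has no component with $\iota_2=-\iota_3$.
\end{proof}

\subsection{Proof of Proposition \ref{law}}
By \eqref{expand} and \eqref{metric}, it suffices to show that
\begin{equation}\label{goal}
\mathcal Q=\p_tO_*(LWZ^2)+\n\cdot O_*(LWZ^2)+O_*(L\widetilde W^2Z^2)
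\end{equation}
and to take real parts. Decompose $\mathcal Q$ into blocks $T_c(f_1,f_2,f_3)$ with $f_n=U_{\la_n}^{\iota_n}$. We may assume that $\mu=\la_1\le\la_2\le\la_3=\la$ and $\la_2\ge1/4$. We multiply $c$ by a smooth cutoff to the block.

A symbol in $S(M)$ that is supported in the block defines an operator
\[
\int K(y)\prod_{n}f_n(x+y_n)\,dy,\qquad|K(y)|\lesssim M(\la_1\la_2\la_3)^2\Big(1+\sum_n\la_n|y_n|\Big)^{-25}.
\]
Below we estimate such operators by Lemma \ref{Ueq}. The polynomial weights that arise have total degree at most $17$, so they are integrable against $K$ on $\R^6$.

\smallskip
\emph{Step 1: the correction.} Put $m=\chi(\xi_3)\,c^\flat/(i\Phi^\flat)$, where $\chi$ is a cutoff to $|\xi_3|\sim\la$ that equals $1$ on the support of $c$. Then $m=0$ unless $\la_2\sim\la$.

If $\iota_2=\iota_3$, then $1/\Phi^\flat\in S(\la^{-1/2})$ by \eqref{subadd}. If $\iota_2=-\iota_3$, then $\Phi^\flat\in S(\Lambda(\mu))$, so $1/\Phi^\flat\in S(1/\Lambda(\mu))$ by \eqref{phase}. In this second case we use Lemma \ref{symbols}(ii) when it applies. Otherwise $\la\lesssim L\jp\mu$, and we use part (i). In all cases
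\[
m\in S(L^{1/2}\jp\mu^4\la^{2N-1/2}).
\]
Put $\M_n=\M_{\la_n}^{\iota_n}$. The equation for $U$ gives
\begin{equation}\label{nf}
T_c=T_{c-i\Phi m}-\p_tT_m+T_m(\M_1,f_2,f_3)+T_m(f_1,\M_2,f_3)+T_m(f_1,f_2,\M_3),
\end{equation}
where omitted arguments are $(f_1,f_2,f_3)$. Summed over all blocks, the terms $T_m$ are $O_*(LWZ^2)$, and the terms $T_m(\M_1,f_2,f_3)$ are $O_*(L\widetilde W^2Z^2)$.

\smallskip
\emph{Step 2: the flux.} The symbol $c-i\Phi m$ lies in $S(L^{1/2}\jp\mu^4\la_2^N\la_3^N)$ and vanishes when $\xi_1+\xi_2+\xi_3=0$. Its kernel therefore satisfies $\int K(y)\prod_nf_n(x+y_n-y_3)\,dy=0$. It follows that
\[
T_{c-i\Phi m}=\n\cdot\int\!\!\int_0^1y_3K(y)\prod_nf_n(x+y_n-\tau y_3)\,d\tau\,dy .
\]
The factor $y_3$ gains $\la_3^{-1}$. So these fluxes sum to $O_*(LWZ^2)$.

\smallskip
\emph{Step 3: the quasilinear terms.} In the last two terms of \eqref{nf}, substitute $\M_\la=\mathcal R_\la-V\cdot\n U_\la$. The terms with $\mathcal R$ are bounded in $L^1(\Ds_x)$ by $L^{1/2}\jp\mu^4W'_\mu c_{\la_2}c_{\la_3}WZ^2$. They sum to $O_*(LW^2Z^2)$.

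In the transport terms, replace $V(x+y_n)$ by $V(x)$. The difference is $O(|y_n|\jp{y_n}^3W(x))$, and $|y_n|$ compensates the derivative on $f_n$. So the errors sum to $O_*(LW^2Z^2)$. With $K$ now the kernel of $m$, what remains is
\[
-\int K(y)\,f_1(x+y_1)\,V(x)\cdot\n_x\big(f_2(x+y_2)f_3(x+y_3)\big)\,dy .
\]
We move $\n_x$ onto $f_1V$. After summation this gives $\n\cdot O_*(LW^2Z^2)+O_*(LW^2Z^2)$, and \eqref{goal} is proved. \qed

\section{Energy estimate}\label{s5}

For a solution on $[0,T]$ put
\[
\E=\sup_{[0,T]}\E_N(t),\qquad\B^2=\sup_{y\in\R^2}\int_0^T\!\!\int W(t,x+y)^2Z(t,x)^2\,dx\,dt .
\]
Both are finite, and $\int_0^T\!\int\widetilde W^2Z^2\lesssim\B^2$.

\subsection{Proof of Theorem \ref{quartic}}
Take $L=1$ and define $E_N=\mathcal H+\int(\ul e+A_0)\,dx$. Dirichlet's principle gives $\mathcal H\sim\|u\|_{L^2}^2$. We also have
\[
\int\ul e\,dx=\big\||\n|^NP_{>1}U\big\|_{L^2}^2,\qquad\|U-u\|_{L^2}\lesssim\delta\E_N,\qquad\|A_0\|_{L^1}\lesssim\delta\E_N^2 .
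\]
Thus $E_N\sim\E_N^2$ by \eqref{equiv}. Integrating \eqref{cons} in $x$ gives $|\frac d{dt}E_N|\lesssim\int\widetilde W^2Z^2\,dx$, which proves the theorem. \qed

\medskip
The same inequality shows that
\begin{equation}\label{incr}
\sup_{[0,T]}|E_N(t)-E_N(0)|\lesssim\B^2 .
\end{equation}

\subsection{A bilinear estimate at top order}
Let $Z_{>L}$ and $Z_{\le L}$ be defined like $Z$, with $P_{>L}$ or $P_{\le L}$ applied to $(h,\omega)$.

\begin{proposition}\label{mor}
There is a dyadic constant $C_1$ with the following property. If $f\in\Us^2$ has frequency of size $\nu$ and $L=C_1\max(\nu,1)$, then
\[
\big\|(\kappa_\nu*|f|^2)^{1/2}Z_{>L}\big\|_{L^2([0,T]\times\R^2)}\lesssim\nu_-^{1/2}\jp\nu^2\|f\|_{\Us^2}(\E+\B).
\]
\end{proposition}

\begin{proof}
By the atomic structure of $\Us^2$ and density, we may take $f=e^{-it\Lambda}f_0$, with $\widehat{f_0}$ smooth and $\|f_0\|_{L^2}=1$. After a finite angular partition and a rotation of coordinates, $\widehat{f_0}$ is supported in the sector
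\[
\{\xi=(\xi_1,\xi_2):\ \xi_2>0,\ c_0\le\xi_1/|\xi|\le2c_0\},
\]
where $c_0$ is a small absolute constant. By \eqref{Lam}, on a slightly larger sector,
\begin{equation}\label{sector}
\p_1\Lambda\sim\jp\nu^{-1/2},\qquad\p_1^2\Lambda\sim\nu^{-1}\jp\nu^{-1/2}.
\end{equation}

Define the following functions of $(t,x_1)$:
\[
\varrho=\int|f|^2dx_2,\qquad\Gamma=\nu_-\jp{\nu_-\cdot}^{-2}*\varrho,\qquad g=\int_t^\infty\Gamma\,dt' .
\]
Then $\kappa_\nu*|f|^2\le\nu_-\Gamma$ and $\Gamma(x_1+y_1)\lesssim\jp{y_1}^2\Gamma(x_1)$. We claim that
\begin{equation}\label{weight}
0\le g\lesssim\jp\nu^{1/2},\qquad\|\Gamma\|_{L^2_tL^\infty_x}\lesssim\jp\nu^{3/4},\qquad|\p_1g|\lesssim\jp\nu^{1/2}\Gamma .
\end{equation}
To prove this, take the Fourier transform in $x_2$ and fix $\xi_2$. The first bound follows from Plancherel in $t$ and the change of variable $\xi_1\mapsto\Lambda(\xi)$. The second follows from Minkowski's inequality and the one-dimensional $L^4_tL^\infty_{x_1}$ Strichartz estimate. That estimate holds by \eqref{sector}, van der Corput's lemma and $TT^*$.

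For the third bound, note that $\p_1\varrho=-\p_t\tilde\varrho$. Here $\tilde\varrho$ is obtained from $\varrho$ by inserting the bilinear symbol
\[
\frac{\xi_1-\xi_1'}{\Lambda(\xi_1,\xi_2)-\Lambda(\xi_1',\xi_2)}.
\]
This symbol has size $\jp\nu^{1/2}$ and is smooth at scale $\nu$, uniformly in $\xi_2$. Hence $|\tilde\varrho|\lesssim\jp\nu^{1/2}\,\nu\jp{\nu\cdot}^{-4}*\varrho$. Since $\varrho\to0$ uniformly as $t\to\infty$, we have $\p_1g=\nu_-\jp{\nu_-\cdot}^{-2}*\tilde\varrho$. This proves \eqref{weight}.

Multiply \eqref{cons} by $g$ and integrate:
\[
\int_0^T\!\!\int\Gamma(\ul e+A_0)=-\Big[\int g(\ul e+A_0)\Big]_0^T+\int_0^T\!\!\int\big(\p_1g\,(\ul q+A)_1+gR\big).
\]
By H\"older's inequality, $\int_0^T\!\int\Gamma WZ^2\lesssim\|\Gamma\|_{L^2L^\infty}\E\B$. Therefore
\[
\int_0^T\!\!\int\Gamma\ul e\le C\jp\nu^{1/2}\int_0^T\!\!\int\Gamma|\ul q|+CL\jp\nu^{5/4}(\E+\B)^2 .
\]
The $L^2_z$-valued multiplier $L^{1/2}\mathcal KP_{>L/2}$ has order $0$, uniformly in $L$. Since $\A\ul\pi=\mathcal KP_{>L/2}\A h$, rule (R2) gives $\int\Gamma|\ul q|\lesssim L^{-1/2}\int\Gamma\ul e$. For large $C_1$ the flux term is absorbed.

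It remains to compare $Z_{>L}$ with $\ul e$. We have $\Lambda^2\omega=\int_{-1}^0(\n_{x,z}\mathcal K)^*\ul v\,dz$. So $P_{>L}h$ and $P_{>L}\n\omega$ are recovered from the $\A^\alpha h$ and the $\A^\alpha\ul v$ by multipliers of orders $-N$ and $1/2-N$. By (R2), $Z_{>L}^2\lesssim\jp\cdot^{-6}*\ul e$. Hence
\[
\int(\kappa_\nu*|f|^2)Z_{>L}^2\,dx\lesssim\nu_-\int\Gamma\ul e\,dx,
\]
and the proposition follows.
\end{proof}

\section{Dispersive estimate and long time existence}\label{s6}

Let $N\ge200$, $s=N-85$ and $\sigma\in\{0,\frac12\}$. Put
\[
w_\la=\la_-^{-\sigma}\jp\la^s,\qquad\|f\|_{X_\sigma}^2=\sum_\la w_\la^2\|f_\la\|_{\Us^2}^2 .
\]
We extend a smooth solution on $[0,T]$ to $\R$ by solving $(\p_t+i\Lambda)u=1_{[0,T]}\N$. By (F3),
\begin{equation}\label{dual}
\|u-e^{-it\Lambda}u_0\|_{X_\sigma}\lesssim\mathcal I_\sigma(T):=\sup\Big|\sum_\la w_\la\int_0^T\jp{\N,P_\la g^{(\la)}}\,dt\Big|.
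\end{equation}
The supremum is over finite families with $\sum_\la\|g^{(\la)}\|_{\Vs^2}^2\le1$. The function $\mathcal I_\sigma$ is continuous and vanishes at $T=0$, because $\N$ is bounded in $\dot H^{-1/2}\cap H^s$ by Lemma \ref{lossy}.

\begin{proposition}\label{boot}
Assume that $\E+\|u\|_{X_\sigma}\le\ep_1$, with $\ep_1$ small.
\begin{itemize}
\item[(a)] If $\sigma=\frac12$, then $\mathcal I_\sigma(T)+\B\lesssim\ep_1^2$.
\item[(b)] Let $\sigma=0$, $0<\theta\le1/100$ and $T_0\ge\max(T,2)$. If $\ep_2:=\ep_1T_0^{1/6+\theta}\le1$, then $\mathcal I_\sigma(T)\lesssim\ep_1\ep_2$ and $\B\lesssim\ep_1^2\log^2T_0$.
\end{itemize}
\end{proposition}

Since $\|u\|_{\widehat W^{20}}\lesssim\|u\|_{H^{22}}\lesssim\ep_1$, the results of the previous sections apply.

\subsection{The bilinear norm and the higher order terms}
By \eqref{equiv}, $\|u_\la\|_{L^\infty L^2}\lesssim\ep_1\jp\la^{-s-84}$. Interpolating as in \eqref{L4} gives
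\begin{equation}\label{V3}
\|u_\la\|_{\Vs^3}\lesssim\ep_1\jp\la^{-s-28}.
\end{equation}
This gain pays for all the losses of derivatives below. Define
\[
\Xi=\sum_\la\jp\la^{s+55/2}\|u_\la\|_{L^4([0,T]\times\R^2)}.
\]
By \eqref{L4}, $\Xi\lesssim\ep_1$ in case (a), and $\Xi\lesssim\ep_1\log T_0$ in case (b). In the latter case we use Bernstein's inequality for $\la\le1/T_0$. In both cases $\Xi^2\lesssim\ep_1$.

Let $Y=[(h,\n\psi)]_{s+27}$. Then $\|W\|_{L^4}+\|Y\|_{L^4}\lesssim\Xi$ on $[0,T]\times\R^2$. On this set, Lemma \ref{lossy} gives
\begin{equation}\label{Nbounds}
\|\N_\la\|_{L^2}\lesssim\la\jp\la^{-s-25}\Xi^2,\qquad\|P_\la(\N-\N^{(2)})\|_{L^{4/3}}\lesssim\la\jp\la^{-s-25}\Xi^3 .
\end{equation}
By \eqref{L4}, the contribution of $\N-\N^{(2)}$ to $\mathcal I_\sigma$ is $O(\Xi^3)$, which is acceptable. Plancherel in time also gives
\begin{equation}\label{mod}
\|Q_{\ge M}u_\la\|_{L^2}\lesssim M^{-1}\la\jp\la^{-s-25}\Xi^2 .
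\end{equation}

Lemma \ref{lossy} shows that $(h,\n\omega)=O_s(Y)$, so $\|Z_{\le L}\|_{L^4}\lesssim L^{85}\Xi$. For each $\nu$, split $Z\le Z_{>L}+Z_{\le L}$ with $L=C_1\max(\nu,1)$. Apply Proposition \ref{mor} to the translates of $u_\nu$. We obtain
\[
\B\lesssim\sum_\nu\jp\nu^{20}\Big(\nu_-^{1/2}\jp\nu^2\|u_\nu\|_{\Us^2}(\E+\B)+\jp\nu^{85}\|u_\nu\|_{L^4}\Xi\Big)\lesssim\ep_1(\ep_1+\B)+\Xi^2 .
\]
This proves the bounds for $\B$ in Proposition \ref{boot}.

\subsection{The quadratic terms}
By \eqref{N2}, $\N^{(2)}$ is a sum of terms $m_0(m_1u^\pm\cdot m_2u^\pm)$. The multipliers satisfy $|m_0|\lesssim|\xi|$ and $|m_1|+|m_2|\lesssim\jp\xi^{1/2}$. We multiply the test functions in \eqref{dual} by $1_{[0,T)}$, which is bounded on $\Vs^2$. After a dyadic decomposition, we must estimate sums
\[
I=\sum_{\mu\lesssim\la}\iint f_{(\mu)}^\pm\,g^\pm\,\tilde g^\pm\,dx\,dt,
\]
where $f_{(\mu)}$ has frequency $\mu$, and $g,\tilde g$ have frequencies comparable to $\la$.

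Let $M_\mu=c\mu_-\la_-^2$ with $c$ small, and abbreviate $Q_<=Q_{<M_\mu}$ and $Q_\ge=Q_{\ge M_\mu}$. By \eqref{phase}, the integral vanishes when $Q_<$ is applied to all three factors. Using the orthogonality in $\mu$, we get $|I|\lesssim I_*+\sum_\mu I_\mu$, where
\begin{align*}
I_*&=\Big(\sum_\mu\|Q_\ge f_{(\mu)}\|_{L^2}^2\Big)^{1/2}\|g\|_{L^4}\|\tilde g\|_{L^4},\\
I_\mu&=\|Q_\ge g\|_{L^2}\|Q_<f_{(\mu)}\cdot\tilde g\|_{L^2}+\|Q_\ge\tilde g\|_{L^2}\|Q_<f_{(\mu)}\cdot Q_<g\|_{L^2}.
\end{align*}
By (F2), \eqref{L4} and \eqref{bil},
\begin{align}
I_\mu&\lesssim\mu_-^{-1/2}\la_-^{-1}(\mu_-/\la_-)^{1/2-\theta}\jp\la^{3/4}\|f_{(\mu)}\|_{\Vs^2}\|g\|_{\Vs^2}\|\tilde g\|_{\Vs^2},\label{Imu}\\
|I|&\lesssim\la_-^{-1}\jp\la\Big(\sum_\mu\mu_-^{-1}\|f_{(\mu)}\|_{\Vs^2}^2\Big)^{1/2}\|g\|_{\Vs^2}\|\tilde g\|_{\Vs^2}.\label{Itot}
\end{align}
In case (a) we take $\theta=1/100$.

In case (b) we first discard the interactions with $\la\lesssim T_0^{-1/3}$. By H\"older's inequality and the factor $m_0$, they contribute $O(T_0^{-1/3}T_0^{1/2}\Xi^2)=O(\ep_1\ep_2)$.

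\smallskip
\emph{The output has the lowest frequency.} Here $f_{(\mu)}=w_\mu m_0^*P_\mu g^{(\mu)}$. By \eqref{Itot}, the total contribution is at most a constant times
\[
\sum_{\la\sim\la'}\la_-^{-1/2-\sigma}\jp\la^{s+3}\|u_\la\|_{\Vs^2}\|u_{\la'}\|_{\Vs^2}.
\]
This is $O(\ep_1^2)$ in case (a), and $O(T_0^{1/6}\ep_1^2)$ in case (b).

\smallskip
\emph{An input has the lowest frequency.} Here $f_{(\mu)}=m_1u_\mu$, $g=m_2u_{\la'}$ and $\tilde g=w_\la m_0^*P_\la g^{(\la)}$, with $\la'\sim\la$. For $\la\gg1$, the hypothesis, \eqref{V3} and \eqref{mod} give
\begin{gather*}
\|g\|_{\Vs^2}\lesssim\ep_1\la^{1/2-s},\qquad\|g\|_{\Vs^3}\lesssim\ep_1\la^{-s-55/2},\\
\|Q_\ge g\|_{L^2}\lesssim\ep_1\mu_-^{-1}\la^{-s-23},\qquad\|\tilde g\|_{\Vs^2}\lesssim\la^{s+1}.
\end{gather*}
We estimate $I_\mu$ once by \eqref{Imu}, and once by putting the products in $L^4\times L^4$. This gives
\[
I_\mu\lesssim\ep_1\|f_{(\mu)}\|_{\Vs^2}\min\big(\mu_-^{-\theta}\la^{9/4},\ \mu_-^{-1}\la^{-21}\big).
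\]
Take the geometric mean with weights $7/8$ and $1/8$. For $\la\gg1$ we then have
\begin{equation}\label{hi}
I_\mu\lesssim\ep_1\la^{-1/2}\mu_-^{-1/7}\|f_{(\mu)}\|_{\Vs^2},\qquad
I_*\lesssim\ep_1\la^{-25}\Big(\sum_\mu\|Q_\ge f_{(\mu)}\|_{L^2}^2\Big)^{1/2}.
\end{equation}

In case (a), \eqref{hi} and (F2) sum to $O(\ep_1^2)$. For $\la\lesssim1$, \eqref{Itot} gives the bound
\[
\ep_1\sum_{\la\sim\la'}w_\la\|u_{\la'}\|_{\Vs^2}\|g^{(\la)}\|_{\Vs^2}\lesssim\ep_1^2 .
\]
This proves (a).

In case (b), Bernstein's inequality gives $\sum_{\mu\le1/T_0}\|f_{(\mu)}\|_{L^1([0,T];L^\infty)}\lesssim\ep_1$. We put $g$ and $\tilde g$ in $L^\infty L^2$, and find that these frequencies contribute $O(\ep_1^2)$.

Now let $\mu>1/T_0$. By \eqref{mod}, $\|Q_\ge f_{(\mu)}\|_{L^2}\lesssim\la_-^{-2}\jp\mu^{-1}\Xi^2$. Since $\tilde g$ carries a factor $\la_-$, the terms $I_*$ sum to
\[
O(T_0^{1/3}\ep_1^3\log^3T_0)=O(\ep_1\ep_2^2).
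\]
For $\la\lesssim1$, \eqref{Imu} bounds $I_\mu$ by $\ep_1\la^{-1/2}(\la/\mu)^\theta\|u_{\la'}\|_{\Vs^2}\|g^{(\la)}\|_{\Vs^2}$. These terms sum to $O(T_0^{1/6+\theta}\ep_1^2)$. For $\la\gg1$, \eqref{hi} gives $O(T_0^{1/7}\ep_1^2)$. The proof of Proposition \ref{boot} is complete. \qed

\subsection{Proof of Theorem \ref{main}}
By time reversal we may take $t\ge0$. Assume first that $u_0\in H^\infty$. By \eqref{equiv}, $E_N(0)\le C_0\ep^2$. Suppose that
\[
\sup_{[0,T]}E_N\le2C_0\ep^2,\qquad\mathcal I_{1/2}(T)\le\ep .
\]
By \eqref{dual}, Proposition \ref{boot}(a) applies with $\ep_1=C\ep$. Together with \eqref{incr}, it improves these bounds to
\[
\sup_{[0,T]}E_N\le C_0\ep^2+C\ep^4,\qquad\mathcal I_{1/2}(T)\le C\ep^2 .
\]
By continuity and the local theory, the solution is global. It satisfies \eqref{concl}, and $\sum_\la w_\la^2\|u_\la\|_{\Vs^2}^2\lesssim\ep^2$ on $[0,\infty)$.

For general data, apply this to $P_{\le L}u_0$ and let $L\to\infty$. The solutions converge in $L^2$, hence in $H^{N-1}$, locally uniformly in time. The bounds pass to the limit by lower semicontinuity.

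A function of finite $2$-variation has a limit at infinity. Hence $e^{it\Lambda}u(t)$ converges in $\dot H^{-1/2}\cap H^s$. It is bounded in $H^{N-1/2}$, so it also converges in $H^{N-1}$. \qed

\subsection{Proof of Theorem \ref{life}}
As above, it suffices to treat smooth data. Fix a small $\theta'>0$, and define $T_0$ by $\ep T_0^{1/6+\theta'}=c$, with $c$ small.

Suppose that $E_N(t_0)\le2C_0\ep^2$. We repeat the continuity argument from time $t_0$, now with $\sigma=0$ and Proposition \ref{boot}(b). It extends the solution to $[t_0,t_0+T_0]$. By \eqref{incr}, $E_N$ changes by at most $C\ep^4|\log\ep|^4$ on this interval.

Since $E_N(0)\le C_0\ep^2$, this step can be repeated $c'\ep^{-2}|\log\ep|^{-4}$ times. The total time is at least
\[
c''\,\ep^{-2-6/(1+6\theta')}|\log\ep|^{-4}.
\]
This exceeds $\ep^{-8+\theta}$ if $\theta'$, and then $\ep$, are small enough. \qed

\section*{Appendix: Sharpness of the low frequency exponent}

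Let $0\le\sigma<1/2$. We construct a family of global smooth solutions for which
\[
\|u_0\|_{\dot H^{-\sigma}\cap H^{N+1}}\to0,\qquad
\sup_t\|u(t)-e^{-it\Lambda}u_0\|_{\dot H^{-\sigma}}\ge c\,\|u_0\|_{\dot H^{-\sigma}\cap H^{N+1}},
\]
with a fixed $c>0$. Let $\chi\ge0$ be a nonzero bump function supported in the disc of radius $1/10$. For small $\ep$ and $\la$ put
\[
\widehat{u_0}(\xi)=\ep\la^{-1}\chi\big(\xi_1/\la-1,\ \xi_2/\la^2\big).
\]
Then $\|u_0\|_{L^2}\sim\ep\la^{1/2}$, so Theorem \ref{main} applies uniformly in $\la$. Let $u^{(1)}=e^{-it\Lambda}u_0$, and let $u^{(2)}$ be the Duhamel integral of $\N^{(2)}$ evaluated at $u^{(1)}$.

For output frequencies $\lesssim1$, the quadratic estimates in the proof of Proposition \ref{boot}(a) use only \eqref{Itot}. They are therefore bilinear bounds on $X_{1/2}$. We also know that $\|u-u^{(1)}\|_{X_{1/2}}\lesssim\ep^2$, and that $\N-\N^{(2)}$ contributes $O(\ep^3)$. Hence
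\[
\sup_t\|P_{\le1}(u-u^{(1)}-u^{(2)})\|_{\dot H^{-1/2}}\lesssim\ep^3 .
\]

Near the frequency $(2\la,0)$, only the product $u^{(1)}u^{(1)}$ contributes to $u^{(2)}$. By \eqref{N2}, its symbol is $-\frac{3i}8\xi_1+O(\la^3)$. All the frequencies involved satisfy $\Lambda(\xi)=\xi_1+O(\la^3)$, so the phase is $O(\la^3)$. At $t=c_1\la^{-3}$, with $c_1$ small, there is thus no cancellation in the Duhamel integral. This part of $u^{(2)}$ has $L^2$ norm
\[
\gtrsim t\la\,\|\widehat{u_0}*\widehat{u_0}\|_{L^2}\sim\ep^2\la^{1/2}.
\]
Fix $\ep$ so small that this dominates the cubic error. At that time,
\[
\|u-u^{(1)}\|_{\dot H^{-\sigma}}\gtrsim\ep^2\la^{1/2-\sigma},\qquad\text{while}\qquad\|u_0\|_{\dot H^{-\sigma}\cap H^{N+1}}\sim\ep\la^{1/2-\sigma}.
\]
Letting $\la\to0$ gives the required family.

\end{document}
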